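\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
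\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\lra}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Universal equation of state in a moat band]{The rigorous derivation of the universal equation of state of 2D bosons in a moat band}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the leading term of the ground state energy of a dilute 2D Bose gas whose kinetic energy vanishes on a circle. For short-range repulsive interactions, hard discs included, the energy per particle at density $\rho$ is $(c_{*}+o(1))(\rho/2)^{4/3}$. The constant $c_{*}>0$ does not depend on the interaction. It is the energy constant of a scale-invariant gas of impenetrable bosons. The factor $1/2$ appears because two such gases with opposite momenta can occupy the same region at no cost. We also show that the momentum distribution of every approximate ground state is asymptotically even. The same results hold for spin-$1/2$ bosons with Rashba coupling. This proves the universality of the energy predicted by Gopalakrishnan, Lamacraft, and Goldbart.
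\end{abstract}

\maketitle

\section{Introduction}
A moat band is a dispersion relation that attains its minimum on a closed curve. It arises for atoms with Rashba spin-orbit coupling \cite{WGJZ,WMZ} and for excitons \cite{MBS}, and it was realized in a driven optical lattice in 2022 \cite{BMP}. An ideal Bose gas in such a band can condense anywhere on the curve, so its ground state is selected by the interaction.

We choose units in which the curve is the unit circle and consider
\begin{equation}\label{eq:H}
H_{N}=\sum_{j=1}^{N}\ve(-i\nabla_{j})+\sum_{1\leq i<j\leq N}v(x_{i}-x_{j}).
\end{equation}
The dispersion is a measurable function on $\R^{2}$ with
\begin{equation}\label{eq:eps}
c(|p|-1)^{2}\leq \ve(p)\leq C(|p|^{2}-1)^{2},\qquad \lim_{|p|\to1}\frac{\ve(p)}{(|p|-1)^{2}}=1.
\end{equation}
The standard examples are $(|p|-1)^{2}$ and $(|p|^{2}-1)^{2}/4$. The potential $v:\R^{2}\to[0,\infty]$ is even and measurable, and
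\begin{equation}\label{eq:v}
v\geq c>0\ \text{ near the origin},\qquad \lim_{R\to\infty}R\int_{|x|>R}v(x)\,dx=0.
\end{equation}
Let $\Lambda$ be a square of side $L$, and let $\rho=N/L^{2}$. We write $E(N,L)$ for the infimum of the quadratic form \eqref{eq:H} over normalized symmetric functions on $\R^{2N}$ that vanish outside $\Lambda^{N}$.

Gopalakrishnan, Lamacraft, and Goldbart \cite[Eq.~(3)]{GLG} predicted that at low density the particles divide equally between opposite momenta, and that each half contributes an energy proportional to $(N/2)^{7/3}L^{-8/3}$ with a coefficient independent of $v$. To identify this coefficient, we magnify the band at $p=(1,0)$. As $h\to0$,
$$h^{-4}\ve(1+h^{2}\tau,h\xi)\to(\tau+\xi^{2}/2)^{2}.$$
Let $x=(t,y)$ be the position dual to $(\tau,\xi)$. Both $t$ and $y$ are space variables. We set
$$\sigma_{0}=-i\pa_{t}-\tfrac12\pa_{y}^{2},\qquad T(\Phi)=\sum_{j=1}^{n}\|\sigma_{0,j}\Phi\|_{L^{2}}^{2}.$$

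\begin{definition}
For an open set $Q\subset\R^{2}$, let $\cD_{n}(Q)$ be the set of normalized, symmetric, smooth functions with compact support in $\{(x_{1},\dots,x_{n})\in Q^{n}:x_{i}\neq x_{j}\text{ for }i\neq j\}$. The energy constant of the impenetrable gas is
\begin{equation}\label{eq:cstar}
c_{*}=\inf\Big\{\frac{|Q|^{4/3}\,T(\Phi)}{n^{7/3}}:\ n\geq1,\ Q=(0,a)\times(0,b),\ \Phi\in\cD_{n}(Q)\Big\}.
\end{equation}
\end{definition}

\begin{theorem}\label{thm:main}
We have $0<c_{*}<\infty$. Under the assumptions \eqref{eq:eps} and \eqref{eq:v},
\begin{equation}\label{eq:main}
\lim_{\substack{\rho\to0\\ \rho^{2/3}L\to\infty}}\frac{E(N,L)}{N(\rho/2)^{4/3}}=c_{*}.
\end{equation}
\end{theorem}

In particular, one may take the thermodynamic limit first and then let $\rho\to0$. The proof also gives the equal occupation of opposite momenta.

\begin{theorem}\label{thm:even}
In the limit of Theorem \ref{thm:main}, consider states in $\Lambda$ with energy $(1+o(1))E(N,L)$. Then every weak limit point of their normalized one-particle momentum distributions is a probability measure on the unit circle that is invariant under $p\mapsto-p$.
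\end{theorem}

The scalar model describes the lower band of a gas with spin-orbit coupling, and we can treat the full two-band model as well. Let $\mathbf{s}$ be the vector of the first two Pauli matrices.

\begin{theorem}\label{thm:rashba}
Theorems \ref{thm:main} and \ref{thm:even} hold, with the same $c_{*}$, for bosons with one-particle space $L^{2}(\R^{2};\C^{2})$ and kinetic energy $(p\cdot\mathbf{s}-1)^{2}$. Here $v$ may take values in the nonnegative matrices on $\C^{2}\otimes\C^{2}$. We require that it is invariant under the exchange of the two particles and satisfies \eqref{eq:v}, with $\|v(x)\|$ in the integral.
\end{theorem}

Mean-field theory selects a single plane wave for some spin-dependent interactions \cite{WGJZ}. By Theorem \ref{thm:rashba}, this phase does not survive in the dilute limit. We make no claim about condensation or about long-range order of the direction of the momenta, and we do not evaluate $c_{*}$.

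For the usual dispersion $|p|^{2}$, the leading term of the energy was established by Dyson \cite{Dyson} and by Lieb and Yngvason \cite{LY3,LY2}. There it is determined by a two-body scattering problem. In a moat band, the limiting gas has no small parameter, and \eqref{eq:cstar} remains a many-body problem.

The renormalization of the interaction near a ring of minima was computed by Yang and Sachdev \cite{YS}, and \cite{GLG} is based on their result. Berg, Rudner, and Kivelson \cite{BRK} obtained the power $\rho^{4/3}$ as a variational upper bound by putting each particle in a long thin box. They also found that tails of order $|x|^{-3}$ contribute at the same order, which explains the decay required in \eqref{eq:v}.

Later work proposed much lower energies. Sedrakyan, Kamenev, and Glazman \cite{SKG} argued for a composite fermion state with energy $\rho^{3/2}$ per particle. The law $\rho^{2}\log^{2}\rho$ was put forward in \cite{SGK} and studied numerically in \cite{WS}, and the law $\rho^{2}$ was proposed in \cite{Kol}. Theorems \ref{thm:main} and \ref{thm:rashba} exclude these laws for potentials satisfying \eqref{eq:v}. To our knowledge, neither the existence of the limit \eqref{eq:main} nor its independence of $v$ has been proved before.

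On the mathematical side, the closest results are the local exclusion principles for repulsive bosons of Lundholm, Portmann, and Solovej \cite{LPS} and of Larson, Lundholm, and Nam \cite{LLN}. They concern powers of the Laplacian. Our exclusion estimates rest on the fact that a nonzero sum of two points of a circle determines the two points, which is the basis of the $L^{4}$ theory of Fefferman \cite{Fef} and C\'ordoba \cite{Cor}. We also split the particles into two groups and condition on one of them. This device is due to L\'evy-Leblond \cite{LL}. It is combined with the Hoffmann-Ostenhof inequality \cite{HO} in \cite{Lewin15,Shen}, and conditioning on general measurements appears in \cite{BH}. Finally, we use localization in Fock space \cite{Lewin11} and the tiling argument of P\'olya \cite{Polya}.

\subsection{Outline of the Proof of Theorem \ref{thm:main}}
A particle of energy $h^{4}$ occupies a tube of size $h^{-2}\times h^{-1}$ that points along its momentum, and we take $h^{3}$ comparable to $\rho$. The upper bound, in Section \ref{sec:upper}, superposes two impenetrable gases with opposite momenta. The lower bound is harder, because the directions of the tubes are not known in advance and may change over distances as short as one tube. We treat each half of the circle separately.

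In Section \ref{sec:excl}, we prove two exclusion estimates. The first says that two particles rarely share a small cell in phase space. The second says that families of tubes with different directions hardly cross. Together they show that the regions occupied by different directions have total area at most $(1+o(1))|\Lambda|$.

These regions may be irregular, while \eqref{eq:cstar} only controls shapes that tile the plane. In Section \ref{sec:conv}, we therefore pass to a semiclassical limit. Every limit point is a superposition of segments that do not cross, and it can be cut along these segments at no cost. The pieces are trapezoids, which do tile the plane. This gives the sharp constant.

\section{Exclusion estimates}\label{sec:excl}
Let $h>0$ be small. We rescale positions, momenta and energy by
$$x=(t,y)=(h^{2}x^{(1)},hx^{(2)}),\qquad p=(h^{2}\tau,h\xi),\qquad H=h^{-4}H_{N}.$$
The box then has area $|\Lambda|=h^{3}L^{2}$. A state is a density matrix on the symmetric $N$-particle space. We write $\gamma$ for its one-particle density matrix, with $\Tr\gamma=N$, and set $\cE=N+\lra{H}$. A function of the momentum also stands for the corresponding Fourier multiplier. For a vector $z$, we put $\lra{z}=(1+|z|^{2})^{1/2}$ and $\Om(z)=\lra{z}^{-4}$.

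Fix a smooth function $0\leq\Pi(p)\leq1$ with compact support in $\mathcal{O}=\{p^{(1)}>0,\ |p^{(2)}|<1\}$. Choose a compact interval $I\subset(-1,1)$ whose interior contains the values of $p^{(2)}$ on $\supp\Pi$. Let $\widetilde\Pi\in C_{c}^{\infty}(\mathcal{O};[0,1])$ equal $1$ near $\supp\Pi$ and near the arc of the circle in $\mathcal{O}$ with $p^{(2)}\in I$. Constants may depend on these choices, on $\ve$ and on $v$. Define
$$\tau_{h}(\xi)=h^{-2}\sqrt{1-h^{2}\xi^{2}},\qquad \sigma=\tau-\tau_{h}(\xi),\qquad V(\xi)=-\tau_{h}'(\xi).$$
On $\supp\widetilde\Pi$, we have $\sigma^{2}\lesssim h^{-4}\ve$ and $1\leq V'\lesssim1$.

Fix an arbitrary translate of the dyadic grid on the $\xi$-axis. For dyadic $K\in[1,4/h]$, let $\cS_{K}$ be the set of its intervals of length $K$ that meet $I/h$. We call them sectors. For each sector $S$, pick $\xi_{S}\in S\cap(I/h)$ and put
$$V_{S}=V(\xi_{S}),\qquad L_{S}x=\big(K^{2}t,\,K(y-V_{S}t)\big),\qquad \Pi_{S}=\widetilde\Pi\;\beta\Big(\frac{\xi-\xi_{S}}{10K}\Big)\beta\Big(\frac{\sigma}{2K^{2}}\Big).$$
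Here $\beta\in C_{c}^{\infty}((-2,2);[0,1])$ equals $1$ on $[-1,1]$. There is $c_{0}>0$ such that $\widetilde\Pi=1$ near the support of the other two factors if $K\leq c_{0}/h$.

The \emph{normalized variables} of $S$ are $z=L_{S}x$ and the dual momentum, measured from $(\tau_{h}(\xi_{S}),\xi_{S})$. In these variables, $\Pi_{S}$ has uniformly bounded support and derivatives. On this support, the curve $\sigma=0$ is a graph with uniformly bounded derivatives and with second derivative at most $-1$. A \emph{cell} $\al$ of $S$ is a unit square in $z$ centered at a point of $\Z^{2}$, which we also call $\al$. A \emph{$K$-box} of $S$ is a unit lattice square in the \emph{box coordinates} $(t,(y-V_{S}t)/K)$. Thus a cell has area $K^{-3}$ and a box has area $K$.

A \emph{measurement} is a positive operator-valued measure $\sM$ on the one-particle space with total mass at most $1$. We complete it by a void outcome. Applying it to every particle gives exchangeable random outcomes $\om_{1},\dots,\om_{N}$. For a small constant $c$, the operators
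$$E_{\al}=c\,\Pi_{S}\lra{L_{S}x-\al}^{-100}\Pi_{S},$$
indexed by all cells of all $S\in\cS_{K}$, form a measurement. Let $n_{\al}$ be the number of outcomes equal to $\al$, and define the \emph{crowding number} by
$$\cN_{K}=\E\sum_{\al}b_{\al},\qquad b_{\al}=n_{\al}1(n_{\al}\geq2).$$

\begin{theorem}\label{thm:crowd}
The following hold uniformly in the translation of the grid.\\
$(i)$ For every state and every $K$, we have $K^{4}\cN_{K}\lesssim\lra{H}$.\\
$(ii)$ Every sequence of states with $h\to0$ has a subsequence for which there are scales $K\to\infty$ with $K\leq h^{-1/4}$ and $K^{4}\cN_{K}=o(\cE)$.
\end{theorem}

The second estimate concerns the directions of the particles. Take a real $\chi\in C_{c}^{\infty}(-1,1)$ with $\int\chi^{2}=1$, and define
$$(\sG f)(x,\xi)=(\chi(-i\pa_{y}-\xi)f)(x),\qquad \lra{f,\sH(dx\,d\xi)f}=|\sG\Pi f|^{2}dx\,d\xi.$$
Then $\sG$ is an isometry and $\sH$ is a measurement. Fix $\kappa\in(0,1/4]$, on which constants may depend, and let $N$ be large. We apply $\sH$ to the first $\lceil\kappa N\rceil$ particles, which we call the sample. Given their outcomes $\om$, the remaining particles are in a conditional state $\Gamma_{\om}$, with one-particle density matrix $\gamma_{\om}$. The average of $\Gamma_{\om}$ is a partial trace of the original state, so its energy and crowding numbers do not exceed the original ones. We regard the kernel of $\gamma_{\om}^{1/2}$ as a function of $x$ with values in $L^{2}$, and put
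$$F(x,\xi)=|\sG\Pi\gamma_{\om}^{1/2}|^{2},\qquad \rho_{S}(x)=\int_{S}F(x,\xi)\,d\xi.$$
A superscript $w$ denotes the average over $[y-w,y+w]$ at fixed $t$. A \emph{Whitney pair} consists of two nonadjacent sectors $S_{1}<S_{2}$ of the same length whose dyadic parents are adjacent.

\begin{theorem}\label{thm:cross}
Let $K\geq8$. To each Whitney pair $(S_{1},S_{2})$ in $\cS_{K}$ and each $K$-box $B$ of $S_{1}$, one can assign a function $\cA(\om)\geq0$ such that $\sum_{S_{1},S_{2},B}\E\cA\lesssim\cE$ and
\begin{equation}\label{eq:cross}
K\int_{B}\rho_{S_{1}}^{w}\rho_{S_{2}}^{w}\,dx\lesssim (w/K)^{1/16}\cA^{2}+K^{1/4}\cA^{3/2},\qquad 1\leq w\leq K.
\end{equation}
\end{theorem}

These two theorems are proved in Sections \ref{sec:cond}--\ref{sec:trans}. We first record their consequences. Let $\fm_{K,\eta}(x)$ be the largest number of mutually nonadjacent $S\in\cS_{K}$ with $\rho_{S}^{w}(x)>\eta$.

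\begin{corollary}\label{cor:area}
Consider states in $\Lambda$ with $h\to0$ and $h^{2}L\to\infty$. Let $\eta>0$, $8\leq K\leq h^{-1/4}$ and $1\leq w\leq K$, and put $\mathcal{R}=\big((1+\eta^{-1/3})(w/K)^{1/32}+o(1)\big)\cE$. Then
\begin{align}
\E\int\fm_{K,\eta}\,dx&\leq(1+o(1))|\Lambda|+C\eta^{-1}\mathcal{R},\label{eq:area}\\
\E\sum_{S\in\cS_{K}}\int\rho_{S}^{w}1(\rho_{S}^{w}\leq\eta)\,dx&\lesssim\eta|\Lambda|+\mathcal{R},\label{eq:thin}\\
N&\lesssim|\Lambda|+\lra{H}.\label{eq:apriori}
\end{align}
\end{corollary}
\begin{proof}
Let $\Lambda^{+}$ be the $h^{-2}$-neighborhood of $\Lambda$ in the original variables. Then $|\Lambda^{+}|=(1+o(1))|\Lambda|$. The kernels of $\Pi$ and $\chi$ decay rapidly, so $\sum_{S}\rho_{S}^{w}$ has mass $o(N)$ outside $\Lambda^{+}$. It therefore suffices to integrate over $\Lambda^{+}$.

For a Whitney pair and a box, let $m=\min(\rho_{S_{1}}^{w},\rho_{S_{2}}^{w})$, $X=\int_{B}m^{2}$ and $Y=\int_{B}m1(m>\eta)$. Then $Y^{2}\leq KX$ and $Y\leq X/\eta$, so also $Y^{3}\leq KX^{2}/\eta$. We use the first or the last inequality, according to which term in \eqref{eq:cross} is larger. This gives
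$$Y\lesssim(1+\eta^{-1/3})(w/K)^{1/32}\cA.$$
Now order the sectors counted by $\fm_{K,\eta}(x)$. Two consecutive ones lie in the two members of a Whitney pair of length at least $K$, and different consecutive pairs give different Whitney pairs. Summing over the lengths, we get for every $K\geq\max(8,w)$
\begin{equation}\label{eq:mult}
\eta\,\E\int(\fm_{K,\eta}-1)_{+}\lesssim(1+\eta^{-1/3})(w/K)^{1/32}\cE.
\end{equation}
This proves \eqref{eq:area}.

Put $\eta_{k}=2^{-k/32}\eta$, and let $S^{k}$ be the $k$-th ancestor of $S$. If $\rho_{S}^{w}\leq\eta$, then there is $k$ with $\rho_{S^{k}}^{w}\leq\eta_{k}$ such that either $\rho^{w}_{S^{k+1}}>\eta_{k+1}$ or $S^{k}$ has the largest scale. There are at most two sectors of the largest scale. Hence
$$\sum_{S}\rho_{S}^{w}1(\rho_{S}^{w}\leq\eta)\leq2\eta+4\sum_{k\geq0}\eta_{k}\fm_{2^{k+1}K,\eta_{k+1}},$$
and \eqref{eq:thin} follows from \eqref{eq:mult}.

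For \eqref{eq:apriori}, take $w=1$ and split $\gamma_{\om}^{1/2}$ with the cutoff $\beta(\sigma/K^{2})$. The part with large $\sigma$ has expected mass $O(K^{-4}\lra{H})$. By \eqref{eq:point} and \eqref{eq:gabor} below, the other part contributes to $\rho_{S}$ at most a $y$-average of the function equal to $CK^{3}(1+\E[b_{\al}|\om])$ on the cell $\al$. Theorem \ref{thm:crowd} then gives
$$\E\sum_{S}\int(\rho_{S}^{1}-CK^{3})_{+}\lesssim K^{-4}\lra{H}.$$
With \eqref{eq:thin} for $\eta=2CK^{3}$, we obtain $\Tr\Pi^{2}\gamma\lesssim K^{3}|\Lambda|+(K^{-1/32}+o(1))\cE$. We apply this in four rotated frames, with cutoffs whose squares sum to at least $1$ near the circle. Only $O(h^{4}\lra{H})$ particles have momenta away from the circle. A large fixed $K$ now gives \eqref{eq:apriori}.
\end{proof}

\subsection{Conditioning on the other particles}\label{sec:cond}
We have no a priori bound on the second moments of local particle numbers. We replace such a bound by weights. Given a measurement $\sM$, a weight $W\geq0$ that depends on $N-2$ unordered outcomes, and a two-body operator $X\geq0$, define
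$$[X]_{W}=N(N-1)\int W(\om_{3},\dots,\om_{N})\,\lra{X\otimes\sM(d\om_{3})\otimes\cdots\otimes\sM(d\om_{N})}.$$
Inequalities on symmetric two-body functions carry over to $[\,\cdot\,]_{W}$, even if they depend on $\om_{3},\dots,\om_{N}$. For sets of outcomes $Z,Z'$ and a one-body operator $A\geq0$, symmetry gives
\begin{align}
[\sM(Z)\otimes\sM(Z')]_{W}&=\E\sum_{i\neq j}1_{Z}(\om_{i})1_{Z'}(\om_{j})W\big((\om_{l})_{l\neq i,j}\big),\label{eq:count1}\\
[A\otimes\sM(Z)]_{W}&=N\int\sum_{j\geq2}1_{Z}(\om_{j})W\big((\om_{l})_{l\neq1,j}\big)\,\lra{A\otimes\sM(d\om_{2})\otimes\cdots\otimes\sM(d\om_{N})}.\label{eq:count2}
\end{align}
We often \emph{mix} two or three measurements, which means that each particle independently chooses one of them with equal probability. Each family of outcomes is then thinned, and $\E b_{\al}$ changes only by a factor bounded above and below.

We also need a pointwise bound. Suppose that the multiplier $m$ has bounded derivatives in the normalized variables of $S$. On $\supp\Pi_{S}$, it agrees with a multiplier whose kernel is a Schwartz function. Hence
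\begin{equation}\label{eq:point}
|m\Pi_{S}f(x)|^{2}\lesssim K^{3}\lra{f,E_{\al}f}\qquad\text{if }|L_{S}x-\al|\lesssim1.
\end{equation}
This holds for vector-valued $f$, so it can be applied to two variables in turn.

The next lemma lets us compare the crowding seen by different measurements.

\begin{lemma}\label{lem:compare}
Let $\sM'$ be a measurement. Suppose that $0\leq A_{\al}\lesssim E_{\al}$ and $\sM'(Z_{\al})\lesssim E_{\al}$ for all cells $\al$ at scale $K$. Then
$$N\sum_{\al}\int1(\om_{j}\in Z_{\al}\text{ for some }j\geq2)\,\lra{A_{\al}\otimes\sM'(d\om_{2})\otimes\cdots\otimes\sM'(d\om_{N})}\lesssim\cN_{K}.$$
\end{lemma}
\begin{proof}
Mixing $\sM'$ with $(E_{\al})$ reduces the left side by at most a factor $2$. Let $n_{\al}$ count the outcomes $\al$ among $\om_{2},\dots,\om_{N}$. We bound the indicator by $1(n_{\al}\geq1)+1(n_{\al}=0)\sum_{j}1_{Z_{\al}}(\om_{j})$. The first term contributes $O(\E b_{\al})$. The second contributes
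$$[A_{\al}\otimes\tfrac12\sM'(Z_{\al})]_{1(n_{\al}=0)}\lesssim[E_{\al}\otimes E_{\al}]_{1(n_{\al}=0)}\lesssim\E b_{\al}.\qedhere$$
\end{proof}

\subsection{Crowding estimates}\label{sec:crowd}
We prove Theorem \ref{thm:crowd}$(i)$ by comparing two scales and then treating the largest scales directly.

\subsubsection{\textbf{Comparing two scales}}
Let $\Theta\geq4$ be dyadic and suppose that $K'=\Theta K\leq c_{0}/h$. Until $\Theta$ is fixed, we display the dependence of constants on it. For $S\in\cS_{K}$, let $S'\in\cS_{K'}$ contain $S$. Then $\Pi_{S'}=1$ on $\supp\Pi_{S}$. We write $\al$ for cells of $S$ and $\al'$ for cells of $S'$. Put $\Om_{\al}(x)=\Om(L_{S}x-\al)$, and let $\Om_{\al}(\al')$ be its value at the center of $\al'$. The cells $\al'$ have bounded diameter in the normalized variables of $S$, and
\begin{equation}\label{eq:overlap}
\sum_{S\subset S'}\sum_{\al}\Om_{\al}(\al')\lesssim\Theta.
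\end{equation}

Let $\psi$ be a symmetric two-body function, and put $\psi'=(\Pi_{S'}\otimes\Pi_{S'})\psi$. We work in the normalized variables of $S$ with $\al=0$. The value of $(\Pi_{S}\otimes\Pi_{S})\psi$ at $(z_{1},z_{2})$ is $\int b\,\widehat{\psi'}$, where $b$ is the symmetrization of $\Pi_{S}(p_{1})\Pi_{S}(p_{2})e^{ip_{1}z_{1}+ip_{2}z_{2}}$. Lemma \ref{lem:division} gives a function $m$ such that $b-m(p_{1}+p_{2})$ vanishes where $\sigma_{1}=\sigma_{2}=0$. By Taylor's formula,
$$b=m(p_{1}+p_{2})+K^{-2}(\sigma_{1}g_{1}+\sigma_{2}g_{2})\qquad\text{on }\supp\widehat{\psi'},$$
with $g_{j}\in C_{c}^{16}$. Up to a factor $(\lra{z_{1}}\lra{z_{2}})^{34}$, the Fourier transform of $m$ is bounded by $C\Om^{2}$, and that of $g_{j}$ by $C_{\Theta}\Om^{2}\otimes\Om^{2}$.

The term with $m$ involves only the diagonal $\psi'(x,x)$. It is unchanged if we apply to this diagonal the projection $P_{S}$ onto $|\xi-2\xi_{S}|\leq40K$. We use the Cauchy-Schwarz inequality, integrate against $\lra{z_{1}}^{-100}\lra{z_{2}}^{-100}$, and return to the variable $x$. For any splitting $\psi'(x,x)=\psi^{\flat}(x)+\psi^{\sharp}(x)$, we obtain
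\begin{align}\label{eq:twobody}
\lra{\psi,E_{\al}\otimes E_{\al}\psi}\leq{}&CK^{-3}\int\Om_{\al}^{2}\big(|P_{S}\psi^{\flat}|^{2}+|\psi^{\sharp}|^{2}\big)dx\\
&+C_{\Theta}K^{-4}\lra{\psi,(\sigma\Pi_{S'}\Om_{\al}^{2}\Pi_{S'}\sigma)\otimes(\Pi_{S'}\Om_{\al}^{2}\Pi_{S'})\psi}.\notag
\end{align}
Moreover, \eqref{eq:point} at scale $K'$ gives
\begin{equation}\label{eq:diag}
K^{-3}\int_{\al'}|\psi'(x,x)|^{2}dx\lesssim\Theta^{3}\lra{\psi,E_{\al'}\otimes E_{\al'}\psi}.
\end{equation}

We mix the measurements $(E_{\al})$ and $(E_{\al'})$. A third one may be mixed in without affecting the argument. In terms of the outcomes of particles $3,\dots,N$, define
$$G_{\al}=\sum_{\al'}\Om_{\al}(\al')b_{\al'},\qquad W_{\al}=\frac{1}{1+n_{\al}+\Theta G_{\al}}.$$
Let $\psi^{\flat}$ be the restriction of $\psi'(x,x)$ to the cells $\al'$ with $n_{\al'}\leq1$. We apply $\sum_{\al}[\,\cdot\,]_{W_{\al}}$ to \eqref{eq:twobody} and estimate each term.

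For $n\geq2$ and $a\geq0$, we have $n(n-1)/(n-1+a)\geq n-2a$. Thus \eqref{eq:count1} and \eqref{eq:overlap} give
$$\cN_{K}\lesssim\sum_{\al}[E_{\al}\otimes E_{\al}]_{W_{\al}}+\Theta^{2}\cN_{K'}.$$

For the term with $\psi^{\flat}$, we use $W_{\al}\leq1$. The function $\psi^{\flat}$ is the same for all $S\subset S'$, and $\sum_{S}P_{S}\lesssim1$. By \eqref{eq:diag} and \eqref{eq:count1}, this term is at most
$$C\Theta^{3}\,\E\sum_{\al'}n_{\al'}(n_{\al'}-1)1(n_{\al'}\leq3)\lesssim\Theta^{3}\cN_{K'}.$$

For the term with $\psi^{\sharp}$, we use $W_{\al}\leq(\Theta\Om_{\al}(\al')b_{\al'})^{-1}$ on the cell $\al'$. By \eqref{eq:overlap}, this term is at most
$$C\Theta^{3}\,\E\sum_{\al,\al'}\Om_{\al}(\al')^{2}\,\frac{n_{\al'}(n_{\al'}-1)1(n_{\al'}\geq4)}{\Theta\Om_{\al}(\al')(n_{\al'}-2)}\lesssim\Theta^{3}\cN_{K'}.$$

For the last term, we use $\Pi_{S'}\Om_{\al}^{2}\Pi_{S'}\lesssim\sum_{\al'}\Om_{\al}(\al')^{2}E_{\al'}$ and \eqref{eq:count2}. Let $n_{\al'}$ now count outcomes of particles $2,\dots,N$. If $W_{\al}$ is evaluated with one outcome $\al'$ removed, then $\Om_{\al}(\al')n_{\al'}W_{\al}\leq2$. Also, $\sum_{\al}\Om_{\al}(x)^{2}\Om_{\al}(\al')\leq C_{\Theta}\Om_{\al'}(x)$. So the last term is at most $C_{\Theta}K^{-4}\cT_{K}$, where
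$$\cT_{K}=N\sum_{S'}\int\lra{(\sigma\Pi_{S'}U_{S'}\Pi_{S'}\sigma)\otimes\sM(d\om_{2})\otimes\cdots\otimes\sM(d\om_{N})},\qquad U_{S'}=\sum_{\al'}\Om_{\al'}1(n_{\al'}\geq1).$$
Since $U_{S'}\lesssim1$, we have $\cT_{K}\lesssim\lra{H}$.

Altogether, $\cN_{K}\leq C\Theta^{3}\cN_{K'}+C_{\Theta}K^{-4}\cT_{K}$. We fix $\Theta\geq2C$ and conclude that
\begin{equation}\label{eq:recursion}
K^{4}\cN_{K}\leq\tfrac12(\Theta K)^{4}\cN_{\Theta K}+C\cT_{K}.
\end{equation}

\subsubsection{\textbf{Handling the largest scales}}\label{sec:top}
Let $K>c_{0}/(\Theta h)$. The normalized variables are then comparable to the original ones, which we use here. Choose an even, nonnegative, smooth function $j$ with integral $1$ and with support so small that $j\lesssim v$ and $\widehat{j}((p_{1}-p_{2})/2)$ does not vanish on $(\supp\widetilde\Pi)^{2}$. We apply Lemma \ref{lem:division} to $b/\widehat{j}$. With $s(p)=(|p|^{2}-1)/(|p|^{2}+1)$, we get on all of $\R^{4}$
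$$b=m(p_{1}+p_{2})\,\widehat{j}\Big(\frac{p_{1}-p_{2}}{2}\Big)+s(p_{1})g_{1}+s(p_{2})g_{2}.$$
Here we use Taylor's formula near $|p_{1}|=|p_{2}|=1$ and division by $s(p_{1})^{2}+s(p_{2})^{2}$ elsewhere. The functions $g_{1},g_{2}$ have $16$ integrable derivatives. As in \eqref{eq:twobody}, we obtain on symmetric functions
$$E_{\al}\otimes E_{\al}\lesssim\Om_{\al}(x_{1})v(x_{1}-x_{2})+(s\,\Om_{\al}^{2}s)\otimes\Om_{\al}^{2}.$$

We now let $\al'$ run over a grid of squares so small that $v\geq c$ for any two points of one square, and we take $E_{\al'}=1_{\al'}$. Then $\E\sum b_{\al'}\lesssim\lra{H_{N}}$. We use the same weights $W_{\al}$. Since $s^{2}\lesssim\ve$, the estimates above for the left side and the last term give $\cN_{K}\lesssim\lra{H_{N}}\lesssim K^{-4}\lra{H}$. Together with \eqref{eq:recursion}, this proves Theorem \ref{thm:crowd}$(i)$.

\subsection{Improved crowding estimates}
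To prove Theorem \ref{thm:crowd}$(ii)$, we use the fact that $U_{S'}$ lives mostly on a small set. Fix $A\geq1$, and split $\sigma$ in $\cT_{K}$ into $\sigma\beta(\sigma/A)$ and the remainder. The remainder contributes at most $Ce([A,4K'^{2}])$, where $e$ is the measure
$$e(J)=\Tr\big(\sigma^{2}\widetilde\Pi^{2}1(|\sigma|\in J)\gamma\big).$$
Its total mass is $O(\cE)$.

For the first part, take a dyadic $K''$ comparable to $K^{1/8}$, and assume that $K''^{2}\geq A$. We mix in the measurement $(E_{\al''})$ at scale $K''$. We define it with a larger interval $I$, so that its sectors cover the frequencies in all $\supp\Pi_{S'}$. Part $(i)$ still applies to it.

Let $B$ be a $K'$-box of $S'$, and let $\Om_{B}$ be the weight $\Om$ in box coordinates, centered at $B$. Put $n_{B}=K^{3}\sum_{\al'}n_{\al'}\int_{B}\Om_{\al'}$. Then $\sum_{S',B}n_{B}\lesssim N$ and $\|U_{S'}\|_{L^{3/2}(B)}\lesssim(K^{-3}n_{B})^{2/3}$. H\"older's inequality and Lemma \ref{lem:strichartz} give
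$$\int_{B}U_{S'}|\sigma\beta(\sigma/A)\Pi_{S'}f|^{2}\leq C_{A}\min(1,K^{-3}n_{B})^{2/3}\sum_{\al''}\Om_{B}(\al'')\lra{f,E_{\al''}f}.$$
The sum runs over the cells of the sectors within distance $21K'$ of $\xi_{S'}$. Set $M_{B}=\sum_{\al''}\Om_{B}(\al'')n_{\al''}$. There are $O(K/K'')$ such sectors, and each has $O(KK''^{3})$ cells per box. Therefore
$$\sum_{S',B}M_{B}\lesssim N,\qquad M_{B}\leq CK^{2}K''^{2}+\sum_{\al''}\Om_{B}(\al'')b_{\al''}.$$
By H\"older's inequality for the sum, the first part of $\cT_{K}$ is at most
$$C_{A}\,\E\sum_{S',B}M_{B}\min(1,K^{-3}n_{B})^{2/3}\leq C_{A}\big(\cN_{K''}+(K''^{2}/K)^{2/3}N\big)\leq C_{A}K^{-1/2}\cE.$$

We iterate \eqref{eq:recursion} $k$ times and use part $(i)$ at the last scale. For fixed $K$ and $k$ and small $h$,
$$K^{4}\cN_{K}\leq C2^{-k}\cE+Ce([A,4\Theta^{2k}K^{2}])+C_{A}K^{-1/2}\cE.$$
Along a subsequence, $e/\cE$ converges vaguely to a finite measure $e_{\infty}$ on $[0,\infty)$. Hence
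$$\limsup_{K\to\infty}\limsup_{h\to0}K^{4}\cN_{K}/\cE\leq Ce_{\infty}([A,\infty)).$$
The right side tends to $0$ as $A\to\infty$. A diagonal choice of $K$ proves Theorem \ref{thm:crowd}$(ii)$.

\subsection{Crossing estimates}\label{sec:trans}
We now prove Theorem \ref{thm:cross}. Let $D_{\xi}=\pa_{t}+V(\xi)\pa_{y}$. On the frequencies selected by $\chi(-i\pa_{y}-\xi)$, the symbol of $-iD_{\xi}$ equals a constant plus $\sigma+O(1)$. This yields the Hoffmann-Ostenhof type inequality
\begin{equation}\label{eq:HO}
\E\int\widetilde F\,dx\,d\xi\lesssim\cE,\qquad \widetilde F=F+|D_{\xi}\sqrt{F}|^{2}.
\end{equation}
Let $\theta$ be a smooth cutoff of bounded size in the box coordinates of a sector $S$, and restrict $\xi$ to an interval within distance $O(K)$ of $S$. On each line of $D_{\xi}$, we apply the one-dimensional inequality $\|g^{2}\|_{C^{1/2}}\lesssim\|g\|_{H^{1}}^{2}$. Integrating over the lines, we get
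\begin{equation}\label{eq:holder}
\int\|(\theta^{2}F)(t,y+V(\xi)t,\xi)\|_{C^{1/2}_{t}}\,dy\,d\xi\lesssim\int_{\supp\theta}\widetilde F\,dx\,d\xi.
\end{equation}
In particular, the right side bounds the mass of $\theta^{2}F$ on every slice $t=\mathrm{const}$.

Fix a Whitney pair, and let $S_{3}$ be the $6K$-neighborhood of $\xi_{S_{1}}$. We use the box coordinates of $S_{1}$. Put $r=K^{-1/8}$, and let $Q$ run over the overlapping squares of side $2r$ centered at points of $r\Z^{2}$. Let $\Om_{Q}$ be the weight $\Om$ at scale $r$, centered at $Q$. We measure the particles outside the sample with the mixture of $\sH$ and $(E_{\al})$. Let $n_{j}(Q)$ be the number of outcomes in $Q\times S_{j}$. For a box $B$, sums and maxima over $Q$ refer to the squares that meet $5B$.

\subsubsection{\textbf{Counting pairs}}
Let $\sH_{Q}=\int\Om_{Q}(x)1_{S_{3}}(\xi)\,\sH(dx\,d\xi)$. We claim that
\begin{equation}\label{eq:trans}
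\sH(Q\times S_{1})\otimes\sH(Q\times S_{2})\lesssim r^{2}K^{4}\sum_{\al}\Om_{Q}(\al)^{2}E_{\al}\otimes E_{\al}+r^{2}\log K\,(A_{Q}\otimes\sH_{Q}+\sH_{Q}\otimes A_{Q}).
\end{equation}
Here $\al$ runs over the cells of $S_{1}$, and the $A_{Q}\geq0$ satisfy $\sum_{\text{all }Q}A_{Q}\lesssim\sigma^{2}\Pi^{2}1_{S_{3}}$.

Let $\Pi_{j}$ be the product of $\Pi\beta(\sigma/K^{2})$ and a smooth cutoff in $\xi$ that equals $1$ on $S_{j}+[-1,1]$ and is supported within $K/4$ of $S_{j}$. By Lemma \ref{lem:weights}, $\Pi_{j}\Om_{Q}\Pi_{j}\lesssim\sH_{Q}$. We split each particle with $\beta(\sigma/K^{2})$. Since $(1-\beta(\sigma/K^{2}))^{2}\leq K^{-4}\sigma^{2}$, every term that contains $1-\beta$ is bounded by the last term of \eqref{eq:trans}. By \eqref{eq:gabor}, the remaining term is bounded by the left side of Lemma \ref{lem:poincare}, applied to $(\Pi_{1}\otimes\Pi_{2})\psi$ with $R=rK^{2}$. That lemma and \eqref{eq:point} prove the claim.

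Define
$$M_{B}=\max_{Q}\sum_{\substack{\text{outcomes }(x,\xi)\\ \xi\in S_{3}}}\Om_{Q}(x),\qquad G_{B}=\sum_{Q,\al}\Om_{Q}(\al)b_{\al},\qquad Y_{B}=\frac{\sum_{Q}n_{1}(Q)n_{2}(Q)}{1+M_{B}+G_{B}}.$$
We apply $[\,\cdot\,]_{W}$ to \eqref{eq:trans} with $W=(1+M_{B}+G_{B})^{-1}$. By \eqref{eq:count1}, we have $[\Om_{Q}(\al)^{2}E_{\al}\otimes E_{\al}]_{W}\lesssim\Om_{Q}(\al)\E b_{\al}$. Removing one outcome lowers $M_{B}$ by at most $1$, so \eqref{eq:count2} gives $[A_{Q}\otimes\sH_{Q}]_{W}\lesssim\Tr A_{Q}\gamma$. We sum over boxes and Whitney pairs and use Theorem \ref{thm:crowd}$(i)$:
\begin{equation}\label{eq:YB}
\E\sum Y_{B}\lesssim r^{2}\log K\,\cE,\qquad \E\sum G_{B}\lesssim K^{-4}\cE.
\end{equation}

\subsubsection{\textbf{Passing to conditional densities}}
The conditional mean of $n_{j}(Q)$ given the sample is $\bar n_{j}(Q)=\frac12\int_{Q}\rho_{S_{j}}\,dx$. To bound the variance, suppose first that $\sH$ is applied to all $N$ particles. Let $n$ outcomes lie in a given set, and let $n_{0}$ of them come from the $k=\lceil\kappa N\rceil$ particles of the sample. Given $n$, the variable $n_{0}$ is hypergeometric, so $\E|n-Nn_{0}/k|^{2}\leq\kappa^{-1}\E n$. Thus the sample predicts $n-n_{0}$ with this mean square error, and the conditional mean does at least as well. Thinning adds a variance of at most $\E n$. Hence
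$$Z_{B}=\sum_{j=1}^{3}\sum_{Q}|n_{j}(Q)-\bar n_{j}(Q)|^{2}\quad\text{satisfies}\quad\E\sum Z_{B}\lesssim N.$$
We define
$$a_{B}=\int_{10B\times S_{3}}\widetilde F\,dx\,d\xi+Z_{B}+\sum_{Q}n_{3}(Q)+\frac{G_{B}}{r}+\frac{Y_{B}}{r^{2}\log K},\qquad \cA=\sum_{B'}\Om_{B}(B')a_{B'}.$$
By \eqref{eq:HO} and \eqref{eq:YB}, we have $\sum\E\cA\lesssim\cE$. The slice bound from \eqref{eq:holder} gives $n_{3}(Q)\lesssim ra_{B}+a_{B}^{1/2}$. Therefore $M_{B}+G_{B}\lesssim r\cA+\cA^{1/2}$. Since $M_{B}\gtrsim1$ when $Y_{B}\neq0$, we obtain
\begin{equation}\label{eq:product}
\sum_{Q}\bar n_{1}(Q)\bar n_{2}(Q)\leq\sum_{Q}n_{1}(Q)n_{2}(Q)+CZ_{B}^{1/2}\cA\lesssim r^{3}\log K\,\cA^{2}+\cA^{3/2}.
\end{equation}

\subsubsection{\textbf{Changing the averaging scale}}
Take a cutoff $\theta$ that equals $1$ on $3B$ and is supported in $5B$. For a shift $d$, put
$$X(d)=K\int(\theta^{2}\rho_{S_{1}})(x)\,(\theta^{2}\rho_{S_{2}})(x+d)\,dx.$$
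We write both densities as superpositions of lines, in box coordinates. Two lines contribute the product of the values of $\theta^{2}F$ at their crossing, divided by the difference of their slopes. The slopes are bounded and differ by at least $1$, so the crossing point is a Lipschitz function of $d$. By \eqref{eq:holder},
$$|X(d)-X(d')|\lesssim|d-d'|^{1/2}\cA^{2},$$
where distances are measured in box coordinates. The average of $X$ over $[-r/2,r/2]^{2}$ is at most $Cr^{-2}\sum_{Q}\bar n_{1}\bar n_{2}$. The left side of \eqref{eq:cross} is at most an average of $X$ over $|d|\leq2w/K$. By \eqref{eq:product}, it is therefore bounded by
$$C\big((w/K)^{1/2}+r^{1/2}+r\log K\big)\cA^{2}+Cr^{-2}\cA^{3/2}.$$
This is \eqref{eq:cross}. Its left side depends only on the sample. Given the sample, $\cA$ is at most its conditional mean with positive probability. So we may replace $\cA$ by this mean, and Theorem \ref{thm:cross} follows.

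\section{Upper Bound, Compactness, and Convergence}\label{sec:conv}

\subsection{The upper bound}\label{sec:upper}
\begin{proposition}\label{prop:upper}
The upper limit of the quotient in \eqref{eq:main} is at most $c_{*}$, and $c_{*}>0$.
\end{proposition}
\begin{proof}
We first show that particles with opposite momenta can avoid each other at arbitrarily small cost. Write $\|k\|_{*}^{2}=\|k\|^{2}+\|\pa_{y}k\|^{2}+\|\sigma_{0}k\|^{2}$, and consider
$$k(x)=\frac1Z\int_{\xi^{2}+\sigma_{0}^{2}\leq R^{2}}\frac{e^{i(\tau t+\xi y)}}{1+\xi^{2}+\sigma_{0}^{2}}\,d\tau\,d\xi,\qquad \sigma_{0}=\tau+\frac{\xi^{2}}{2},\qquad Z=\pi\log(1+R^{2}).$$
Then $|k|\leq k(0)=1$ and $\|k\|_{*}^{2}=4\pi^{2}/Z$. Since $k$ is smooth and even in $y$, we have $1-k=O(|t|+y^{2})$. So the function $(1-k)\beta(t/s^{2})\beta(y/s)$ has norm $O(s^{3/2})$ as $s\to0$. After adding it to $k$, we may assume that $k=1$ near $0$, that $|k|\leq1$, and that $\|k\|_{*}$ is as small as we wish.

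Fix a rectangle $Q$ and $\Phi\in\cD_{n}(Q)$, and put
$$\Xi(x,x')=\Phi(x_{1},\dots,x_{n})\overline{\Phi(x_{1}',\dots,x_{n}')}\prod_{i,j}\big(1-k(x_{i}-x_{j}')\big).$$
Near $p=(-1,0)$, the relevant operator is $\overline{\sigma_{0}}=i\pa_{t}-\frac12\pa_{y}^{2}$. Applying it to $k(x_{i}-x_{j}')$ in the variable $x_{j}'$ gives $(\sigma_{0}k)(x_{i}-x_{j}')$. By Leibniz's rule,
$$\|\Xi\|^{2}=1+O(\|k\|_{*}),\qquad \sum_{i}\big(\|\sigma_{0,x_{i}}\Xi\|^{2}+\|\overline{\sigma_{0}}_{,x_{i}'}\Xi\|^{2}\big)=2T(\Phi)+O(\|k\|_{*}),$$
with constants depending on $\Phi$. Here a product of two factors $\pa_{y}k$ involves two different partners, so its $L^{2}$ norm is $O(\|k\|_{*}^{2})$.

We fix $k$, multiply $\Xi$ by $\exp(ih^{-2}\sum_{i}(t_{i}-t_{i}'))$, symmetrize and normalize. Different assignments of the primes have Schwartz Fourier transforms centered at distance at least $h^{-2}$. So the cross terms in the norm and in the kinetic energy vanish as $h\to0$. By \eqref{eq:eps} and dominated convergence, the rescaled kinetic energy tends to $2T(\Phi)+O(\|k\|_{*})$.

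Choose $h$ so that $2nh^{3}/|Q|=(1+\delta)\rho$. Since $h^{2}L\to\infty$, the box contains at least $N/(2n)$ disjoint translates of $Q$. We put a copy of our function in each of them and take the symmetrized product. Its one-particle density matrix is the sum of those of the copies, so kinetic energies add. In the original variables, all distances between particles exceed $c/h$, and the two-particle density is $O(h^{6})$. By \eqref{eq:v}, the interaction energy per particle is $o(h^{4})$. Tracing out the surplus particles does not increase the energy per particle. We let $h\to0$, then $\|k\|_{*}\to0$ and $\delta\to0$, and finally optimize over $\Phi$. This proves the first claim.

For the second, let $C$ be the constant in \eqref{eq:apriori}, and choose $h$ so that $N=2C|\Lambda|$. Then $\lra{H}\geq|\Lambda|$ in every state. Hence $E(N,L)\gtrsim N\rho^{4/3}$, and the first claim gives $c_{*}>0$.
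\end{proof}

\subsection{Energy estimates for the impenetrable gas}
By Proposition \ref{prop:upper}, the pressure
$$\fp=\max_{\varrho\geq0}(\varrho-c_{*}\varrho^{7/3})$$
is finite. By a trapezoid, we mean one whose parallel sides lie on lines $t=\mathrm{const}$. Translates of a trapezoid $Q$ and of $-Q$ tile the plane, and the map $\Phi(x)\mapsto\overline{\Phi(-x)}$ preserves $T$. We fill large rectangles with copies of $\Phi$ and use \eqref{eq:cstar} to obtain
\begin{equation}\label{eq:polya}
n\leq T(\Phi)+\fp|Q|,\qquad \Phi\in\cD_{n}(Q).
\end{equation}

We need this inequality for functions that are only nearly impenetrable. Call particle $i$ \emph{close} if $K^{2}|t_{i}-t_{j}|\leq4$ and $K|y_{i}-y_{j}|\leq4$ for some $j\neq i$. Put
$$\cC(\Phi)=\sum_{i}\int1(i\text{ is close})\big(K^{4}|\Phi|^{2}+K^{2}|\pa_{y_{i}}\Phi|^{2}\big).$$
We extend $n$, $T$ and $\cC$ linearly to mixtures $\Gamma$ of bosonic states with different particle numbers.

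\begin{lemma}\label{lem:cut}
If $K\geq1$ and $\Gamma$ is supported in a trapezoid $Q$, then
$$n(\Gamma)\leq\big(T(\Gamma)^{1/2}+C\cC(\Gamma)^{1/2}\big)^{2}+\fp|Q|.$$
\end{lemma}
\begin{proof}
Write $z=(K^{2}t,Ky)$ and $b(z)=\beta(z^{(1)})\beta(z^{(2)})$, and measure distances in the maximum norm of $z$. Let $g$ be smooth and nondecreasing, with $g=0$ on $(-\infty,0]$ and $g=1$ on $[1,\infty)$. Define
$$\vartheta_{j}=\frac{\pi}{2}\,g\Big(\sum_{a\in\Z^{2}}b(z_{j}-a)\,g\Big(\sum_{l}b(z_{l}-a)-1\Big)\Big).$$
Then $\vartheta_{j}=0$ unless $j$ is close, and $\vartheta_{j}=\pi/2$ if another particle is within distance $1/2$ of $z_{j}$. The first and second derivatives of $\vartheta_{j}$ in $z_{i}$ are bounded. They vanish unless $i$ is close, $|z_{i}-z_{j}|\leq4$, and no other particle is at distance less than $1/2$ from $z_{j}$. For a given $i$, this leaves a bounded number of indices $j$.

For a set $A$ of particles, put $f_{A}=\prod_{j\in A}\cos\vartheta_{j}\prod_{j\notin A}\sin\vartheta_{j}$. Then $f=(f_{A})_{A}$ is a unit vector. Its first and second derivatives in $z_{i}$ have norm at most $C1(i\text{ is close})$. Therefore
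$$T(f\Phi)^{1/2}\leq T(\Phi)^{1/2}+C\cC(\Phi)^{1/2},\qquad \sum_{A}|A|\,\|f_{A}\Phi\|^{2}\geq n-K^{-4}\cC(\Phi).$$
If the variables outside $A$ are fixed, then $f_{A}\Phi$ is symmetric in the remaining ones and vanishes near their diagonals. After mollification, \eqref{eq:polya} applies to it. We integrate over the fixed variables, sum over $A$, and average over the mixture.
\end{proof}

\subsection{Limit points satisfy the pressure bound}
Our limit points will consist of a phase space density $f$ and an energy density $e$. Let $B=[0,M]^{2}$ with coordinates $(t,y)$. Let $e$ be a finite measure on $B$, and let $f$ be a finite measure with compact support in $B\times\R$. The last coordinate $u$ is a slope, and we put $D=\pa_{t}+u\pa_{y}$. We write $|e|$ and $|f|$ for the total masses. Let $\rho_{J}$ be the spatial marginal of $1(u\in J)f$, and let $\rho_{J}^{\ell}$ be its average over $[y-\ell,y+\ell]$.

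\begin{proposition}\label{prop:limit}
Assume the following.\\
$(a)$ For all smooth $\phi(t,y,u)$, we have $|\int D\phi\,df|\leq2A^{1/2}\|\phi\|_{L^{2}(f)}$.\\
$(b)$ For all smooth $\phi(t,y)$ with values in $[0,1]$ and support in a trapezoid $Q$,
$$\|\phi\|_{L^{2}(f)}^{2}\leq\big(\|\phi\|_{L^{2}(e)}+\|D\phi\|_{L^{2}(f)}\big)^{2}+\fp|Q|.$$
$(c)$ For all disjoint compact intervals $J_{1},J_{2}$, we have $\int\rho_{J_{1}}^{\ell}\rho_{J_{2}}^{\ell}\to0$ as $\ell\to0$.\\
Then, for $0<\ell\leq1$ and $0<\eta<1/(8+2M)$,
$$|f|-|e|\leq\fp\,|\{\rho_{\R}^{\ell}>\eta^{7}\}|+\frac{C_{M}}{|\log\eta|}(1+A+|f|+|e|).$$
\end{proposition}
\begin{proof}
Put $\delta=1/|\log\eta|$. We parametrize lines by $\la=(y_{0},u)$ and $y_{\la}(t)=y_{0}+ut$. In the coordinates $(t,\la)$, assumption $(a)$ says that $\pa_{t}f=2qf$ with $\|q\|_{L^{2}(f)}^{2}\leq A$. Disintegration in $\la$ gives
$$f=g_{\la}(t)^{2}dt\,\nu(d\la),\qquad 0\leq g_{\la}\in H^{1}(\R),\qquad\|g_{\la}\|_{L^{2}}=1,\qquad\int\|g_{\la}'\|_{L^{2}}^{2}\,d\nu\leq A.$$
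By $(c)$ and Fatou's lemma, almost every pair of nonparallel lines satisfies
\begin{equation}\label{eq:nocross}
g_{\la}(t)g_{\la'}(t)=0\qquad\text{if }y_{\la}(t)=y_{\la'}(t).
\end{equation}
Consider the image of $\nu$ under $\la\mapsto(\la,g_{\la})\in\R^{2}\times C_{0}(\R)$. We keep only the lines that are mapped into its support. They have full measure, and by continuity \eqref{eq:nocross} holds for all distinct pairs of them.

\emph{Cutting along lines.} Let $I$ be a compact interval and let $\zeta\in C_{c}^{\infty}(I^{\circ};[0,1])$. Let $\cL_{I}$ be the set of lines with $g_{\la}>0$ on $I$. These lines do not meet over $I$, so they are totally ordered. Take $\la_{1}\leq\la_{2}$ in $\cL_{I}$, and let $\Sigma=\{t\in I^{\circ},\ y_{\la_{1}}(t)\leq y\leq y_{\la_{2}}(t)\}$. We use $(b)$ with
$$\phi=\zeta(t)\,k\Big(\frac{y-y_{\la_{1}}(t)}{s}\Big)k\Big(\frac{y_{\la_{2}}(t)-y}{s}\Big),$$
where $k$ increases smoothly from $0$ at $-2$ to $1$ at $-1$.

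Consider the derivative $D$ of the factor belonging to $\la_{j}$, along a line $\la$. It vanishes if $\la$ is parallel to $\la_{j}$. Otherwise, it tends to $0$ pointwise as $s\to0$ and is bounded by $C/|t-t_{*}|$, where $t_{*}$ is the value of $t$ at the crossing. If $t_{*}\notin I$, this bound is uniformly bounded on $\supp\zeta$. If $t_{*}\in I$, then $g_{\la}(t_{*})=0$ by \eqref{eq:nocross}, and Hardy's inequality gives $\int g_{\la}^{2}|t-t_{*}|^{-2}dt\leq4\|g_{\la}'\|^{2}$. By dominated convergence,
\begin{equation}\label{eq:sweep}
\int_{\Sigma\times\R}\big(\zeta^{2}-(1+\delta^{-1})\zeta'^{2}\big)\,df\leq(1+\delta)e(\Sigma)+\fp|\Sigma|.
\end{equation}

For a compact set $\cL\subset\cL_{I}$, let $\Sigma(\cL,I)=\{(t,y_{\la}(t)):t\in I^{\circ},\ \la\in\cL\}$. We obtain this set from the trapezoid between the extreme lines of $\cL$ by removing the gaps one at a time. At each stage we have finitely many disjoint sets of the kind just considered. Hence \eqref{eq:sweep} also holds for $\Sigma(\cL,I)$. By \eqref{eq:nocross}, only the lines in $\cL$ contribute to its left side.

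\emph{Choosing the cutoffs.} We discard the lines with $\|g_{\la}'\|^{2}>1/\eta$, which have mass at most $\eta A$. The others satisfy $g_{\la}^{2}\leq2\eta^{-1/2}$. For such a line, the function $\zeta=\min(1,\delta\log_{+}(g_{\la}/\eta^{2}))$ satisfies
\begin{equation}\label{eq:logcut}
\int\big(\zeta^{2}-(1+\delta^{-1})\zeta'^{2}\big)g_{\la}^{2}\,dt>1-\eta-2\delta\|g_{\la}'\|^{2}.
\end{equation}
Its support lies inside finitely many disjoint intervals with rational endpoints on which $g_{\la}>\eta^{2}/2$. On each interval, we may replace $\zeta$ by a smooth function from a fixed countable family without losing \eqref{eq:logcut}. There are only countably many choices. So, after discarding a further mass $\eta$, we can divide the lines into finitely many disjoint compact sets, on each of which one choice works.

We thus obtain finitely many triples $(\cL_{k},I_{k},\zeta_{k})$. The sets $\Sigma_{k}=\Sigma(\cL_{k},I_{k})\subset B$ are disjoint by \eqref{eq:nocross}. The corresponding left sides of \eqref{eq:sweep} sum to at least $|f|-C\delta(1+A+|f|)$.

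\emph{Estimating the area.} Let $a_{k}$ be the measure on $\cL_{k}$ given by $a_{k}(\cL)=|\Sigma(\cL,I_{k})|$. We take the Hahn decomposition of $|I_{k}|\nu-\eta a_{k}$. The negative set contributes at most $2\eta^{1/2}|\Sigma_{k}|$ to the left side of \eqref{eq:sweep}. We replace each $\cL_{k}$ by a large compact subset of the positive set, and lose at most $2\eta^{1/2}M^{2}+\eta$ in total.

For a compact $\cL\subset\cL_{k}$, the length of the slice of $\Sigma(\cL,I_{k})$ at $t$ is the width of a trapezoid minus the widths of the gaps. It is affine and nonnegative in $t$, so it is at most $2a_{k}(\cL)/|I_{k}|\leq2\nu(\cL)/\eta$. The same slice carries mass at least $\eta^{4}\nu(\cL)/4$. Hence $\rho_{\R}\geq(\eta^{5}/8)1_{\Sigma}$, where $\Sigma=\bigcup_{k}\Sigma_{k}$. It follows that
$$|\Sigma|=\int1_{\Sigma}^{\ell}\leq|\{1_{\Sigma}^{\ell}>\eta\}|+\eta M(M+2)\leq|\{\rho_{\R}^{\ell}>\eta^{7}\}|+\eta M(M+2).$$
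Summing \eqref{eq:sweep} over $k$ completes the proof.
\end{proof}

\subsection{Compactness and the lower bound}
\begin{theorem}\label{thm:half}
Consider states in $\Lambda$ with $h\to0$, $h^{2}L\to\infty$, $N\to\infty$ and $\cE\lesssim|\Lambda|$. Then
$$\Tr(\Pi^{2}\gamma)-\Tr(h^{-4}\ve\,\Pi^{2}\gamma)\leq(\fp+o(1))|\Lambda|.$$
\end{theorem}
\begin{proof}
It suffices to prove this along a subsequence of any given sequence. We take the subsequence and the scales $K$ from Theorem \ref{thm:crowd}$(ii)$. Fix a small dyadic $\kappa$ and a large $M$.

We use the localization of a bosonic state by a contraction $J$; see \cite{Lewin11}. It is obtained by applying the isometry $f\mapsto Jf\oplus(1-J^{*}J)^{1/2}f$ to every particle and tracing out the second summand. The result is a bosonic state with one-particle density matrix $J\gamma J^{*}$.

\emph{Step 1. Localization.} By averaging, we can translate the grid so that $\Pi\gamma\Pi$ has mass $O(\kappa N)$ on the frequencies $\xi$ within $3\kappa K$ of the endpoints of the sectors $S\in\cS_{K}$. Let $0\leq\chi_{S}(\xi)\leq1$ be smooth, equal to $1$ on the rest of $S$, and supported in $S$ at distance more than $2\kappa K$ from its endpoints. Put $J_{S}=\chi_{S}\beta(\sigma/K^{2})\Pi$.

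With $a_{S}=(1-h^{2}\xi_{S}^{2})^{1/2}$, we make the area-preserving change of variables
$$t'=\frac{t}{a_{S}},\quad y'=a_{S}(y-V_{S}t),\qquad \tau'=a_{S}\big(\tau-\tau_{h}(\xi_{S})+V_{S}(\xi-\xi_{S})\big),\quad \xi'=\frac{\xi-\xi_{S}}{a_{S}}.$$
This includes the removal of a plane wave. For the sector $S$, we take $\sigma_{0}$, $T$ and $\cC$ in these variables. On $\supp J_{S}$, Taylor expansion gives
$$a_{S}\sigma=\tau'+\xi'^{2}/2+O(hK^{3}),\qquad h^{-4}\ve=(1+o(1))a_{S}^{2}\sigma^{2}.$$
We call $(t',Y,u)=(t',y'/K,\xi'/K)$ the macroscopic variables. In them, $u$ is bounded on $S$ and $a_{S}D_{\xi}=\pa_{t'}+(u+o(1))\pa_{Y}$.

For each $S$, we tile the $(t',Y)$-plane by squares $B$ of side $M$. Let $0\leq\theta_{B}\leq1$ be supported in $B$ at distance more than $1$ from $\pa B$, equal to $1$ at distance more than $\sqrt M$, and have first and second derivatives $O(M^{-1/2})$. We translate the tiling so that these cutoffs remove a fraction $O(M^{-1/2})$ of $\Tr J_{S}\gamma J_{S}$. Let $N_{B}$, $T_{B}$, $\cC_{B}$ be the values of $n$, $T$, $\cC$ in the localization of $\Gamma_{\om}$ by $\theta_{B}J_{S}$. For a smooth function $\phi(t',Y)$,
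\begin{equation}\label{eq:comm}
[\sigma_{0},\phi]=-i\big(\pa_{t'}\phi+(\pa_{Y}\phi)\,\xi'/K\big)-\tfrac12K^{-2}\pa_{Y}^{2}\phi.
\end{equation}
Therefore, with $C$ independent of $\kappa$ and $M$,
\begin{equation}\label{eq:reduce}
\Tr(\Pi^{2}\gamma)-\Tr(h^{-4}\ve\,\Pi^{2}\gamma)\leq\E\sum_{S,B}(N_{B}-T_{B})+C\big(\kappa+M^{-1/2}+o(1)\big)|\Lambda|.
\end{equation}
From now on, constants may depend on $\kappa$ and $M$.

\emph{Step 2. Error terms.} The operators $J_{S}1_{dx}J_{S}$ form a measurement with outcomes $(S,x)$, which describes the positions in the states localized by the $J_{S}$. We apply Lemma \ref{lem:compare} to it. We take $A_{\al}=J_{S}(1_{\al}+K^{-2}\xi'1_{\al}\xi')J_{S}$, and for $Z_{\al}$ a fixed dilate of the cell $\al$. The hypotheses follow from \eqref{eq:point}. A further localization by a smooth function of $(t',Y)$ only deletes particles and multiplies the others by this function. Hence
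$$\E\sum_{S,B}\cC_{B}\lesssim K^{4}\cN_{K}=o(|\Lambda|).$$
Next, let
$$r_{B}=\sum_{k=0}^{1}\big\|\sG\big(\theta_{B}(\xi'/K)^{k}J_{S}\gamma_{\om}^{1/2}\big)-\theta_{B}u^{k}\chi_{S}\,\sG\Pi\gamma_{\om}^{1/2}\big\|^{2}.$$
By Lemma \ref{lem:weights}, $\E\sum r_{B}\lesssim K^{-2}\cE$. Choose $\iota\to0$ with $\E\sum(\cC_{B}+r_{B})\leq\iota|\Lambda|$.

Let $\cA_{B}^{(k)}$ be the sum of the functions $\cA$ of Theorem \ref{thm:cross} over the Whitney pairs of length $2^{-k}K\geq8$ inside $S$ and over their boxes that meet $B$. We define
$$\cW_{B}=N_{B}+T_{B}+\int_{3B\times S}\widetilde F\,dx\,d\xi+\sum_{k}2^{-k}\cA_{B}^{(k)}+\iota^{-1}(\cC_{B}+r_{B}).$$
Each of those boxes meets a bounded number of squares $B$, so $\E\sum\cW_{B}\lesssim|\Lambda|$.

\emph{Step 3. Compactness.} Put $\hat\rho_{S}=\int\chi_{S}^{2}F\,d\xi$. Fix $R$, a small $\eta$, and $\ell\leq\kappa$. We claim that, uniformly over all $(\om,S,B)$ with $\cW_{B}\leq RK$,
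\begin{equation}\label{eq:local}
N_{B}-T_{B}\leq\fp\,|\{x\in B:\hat\rho_{S}^{\ell K}(x)>\eta^{7}\}|+\frac{C(K+\cW_{B})}{|\log\eta|}+o(K).
\end{equation}
Here $C$ does not depend on $R$, $\eta$ or $\ell$.

Take any sequence of such triples. In the macroscopic variables, define
$$f_{h}=K^{-1}\theta_{B}^{2}\chi_{S}^{2}F\,dx\,d\xi,\qquad e_{h}=K^{-1}|\sigma_{0}g|^{2}dx,\qquad g=\theta_{B}J_{S}\gamma_{\om}^{1/2}.$$
After translation, these measures have bounded masses and supports. Along a subsequence, they converge weakly to $f$ and $e$, and $a_{S}$ and $\cW_{B}/K$ converge. We check the assumptions of Proposition \ref{prop:limit}.

The term $\widetilde F$ in $\cW_{B}$ gives $(a)$ with $A\lesssim\lim\cW_{B}/K$. It also shows that the integral of a smooth function of $(Y,u)$ over a slice of $f_{h}$ is H\"older continuous in $t'$, uniformly in $h$. So every slice of $f_{h}$ converges weakly, and the $Y$-averages of the spatial marginals converge almost everywhere. This remains true if a continuous weight in $u$ is inserted.

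Since $r_{B}=o(K)$, formula \eqref{eq:comm} and Lemma \ref{lem:weights} give
$$K^{-1}\|\phi g\|^{2}\to\|\phi\|_{L^{2}(f)}^{2},\qquad K^{-1}\|[\sigma_{0},\phi]g\|^{2}\to\|D\phi\|_{L^{2}(f)}^{2}.$$
We localize once more by $\phi$ and apply Lemma \ref{lem:cut}. Since $\cC_{B}=o(K)$, this proves $(b)$.

For $(c)$, take disjoint compact neighborhoods of $J_{1}$ and $J_{2}$. The corresponding pairs of frequencies in $S$ are covered by Whitney pairs of lengths $2^{-k}K$ with $k$ bounded. For these, we have $\cA\leq2^{k}RK$. So \eqref{eq:cross}, with $w$ comparable to $\ell'K$, and Fatou's lemma give
$$\int\rho_{J_{1}}^{\ell'}\rho_{J_{2}}^{\ell'}\leq C_{J_{1},J_{2},R}\,(\ell')^{1/16}$$
for small $\ell'$. The last term of \eqref{eq:cross} contributes $O(K^{-1/4})$ and disappears in the limit.

We have $(N_{B}-T_{B})/K\to|f|-|e|$. We apply Proposition \ref{prop:limit} with averaging length $\ell\lim a_{S}$. The area of a strict superlevel set is lower semicontinuous under almost everywhere convergence, and $\theta_{B}^{2}\hat\rho_{S}\leq\hat\rho_{S}$. This proves \eqref{eq:local}.

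\emph{Step 4. Summation.} Fix $\eta_{0},\ell_{0}\in(0,1)$. Call $B$ \emph{active} if $\rho_{S}^{\ell_{0}K}>\eta_{0}$ somewhere in $B$. The slice bound from \eqref{eq:holder} shows that an active square has $\cW_{B}\gtrsim\eta_{0}\ell_{0}K$. We divide the squares into three classes.

For an inactive square, $N_{B}\leq2\int_{B}\rho_{S}^{\ell_{0}K}+2r_{B}$. By \eqref{eq:thin}, these squares contribute at most
$$C\big(\eta_{0}+\eta_{0}^{-1/3}\ell_{0}^{1/32}+o(1)\big)|\Lambda|$$
to the sum in \eqref{eq:reduce}.

For a square with $\cW_{B}>RK$, Lemma \ref{lem:cut} with $Q=B$ gives $N_{B}-T_{B}\leq(\fp M^{2}/R+C\iota^{1/2})\cW_{B}$. These squares contribute at most $(C/R+o(1))|\Lambda|$.

To the remaining squares, we apply \eqref{eq:local} and $K\lesssim\cW_{B}/(\eta_{0}\ell_{0})$. If $\hat\rho_{S}^{\ell K}(x)>\eta^{7}$, then some sector of length $\kappa K$ that meets $\supp\chi_{S}$ has averaged density greater than $\kappa\eta^{7}$ at $x$. The small sectors obtained from different $S$ are not adjacent. So \eqref{eq:area}, at scale $\kappa K$ and with $w=\ell K$, gives
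$$\E\sum_{S}|\{\hat\rho_{S}^{\ell K}>\eta^{7}\}|\leq\big(1+C_{\eta}\ell^{1/32}+o(1)\big)|\Lambda|.$$

Adding the three contributions, we find
$$\limsup\frac{1}{|\Lambda|}\E\sum_{S,B}(N_{B}-T_{B})\leq\fp+C\Big(\eta_{0}+\eta_{0}^{-1/3}\ell_{0}^{1/32}+\frac{1}{\eta_{0}\ell_{0}|\log\eta|}+\frac1R\Big)+C_{\eta}\ell^{1/32}.$$
We let $1/R$, $\ell$, $\eta$, $\ell_{0}$, $\eta_{0}$ tend to $0$ in this order. Finally, we let $M\to\infty$ and $\kappa\to0$ in \eqref{eq:reduce}.
\end{proof}

\subsection{Convergence of the energy}
\begin{proof}[\textbf{Proof of Theorems \ref{thm:main} and \ref{thm:even}}]
Take states of energy $(1+o(1))E(N,L)$. By Proposition \ref{prop:upper}, this energy is $O(N\rho^{4/3})$. Along a subsequence, the momentum distributions therefore converge weakly to a probability measure $\mu$ on the unit circle. For all but countably many diameters, the two open half circles have masses $\mu_{+}+\mu_{-}=1$. Fix such a diameter. Our assumptions are invariant under rotations, and the orientation of $\Lambda$ played no role. So we may choose coordinates in which a given half circle lies in $\mathcal{O}$.

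Suppose that $\mu_{\Pi}=\int\Pi^{2}d\mu>0$. Let $\varrho_{*}$ be the maximizer in the definition of $\fp$, and choose $h^{3}=\rho\mu_{\Pi}/\varrho_{*}$. Then $\Tr(\Pi^{2}\gamma)/|\Lambda|\to\varrho_{*}$. By Theorem \ref{thm:half},
$$\liminf\frac{\Tr(\ve\,\Pi^{2}\gamma)}{N\rho^{4/3}}\geq c_{*}\mu_{\Pi}^{7/3}.$$
We add the corresponding inequality for the opposite half plane, and let the two cutoffs increase to $1$ on the open half circles. This gives
$$\liminf\frac{E(N,L)}{N\rho^{4/3}}\geq c_{*}\big(\mu_{+}^{7/3}+\mu_{-}^{7/3}\big)\geq2^{-4/3}c_{*}.$$
Together with Proposition \ref{prop:upper}, this proves Theorem \ref{thm:main}.

Equality forces $\mu_{+}=1/2$ for all but countably many half circles. Subtracting the masses of two such half circles, we get $\mu(J)=\mu(-J)$ for a dense family of arcs $J$. This proves Theorem \ref{thm:even}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:rashba}}]
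The matrix $p\cdot\mathbf{s}$ has eigenvalues $\pm|p|$ and eigenvectors $e_{\pm}(p)=(1,\pm e^{i\arg p})/\sqrt2$. In terms of the components $f_{\pm}=e_{\pm}^{*}f$, the kinetic energy is
$$\|(|p|-1)f_{+}\|^{2}+\|(|p|+1)f_{-}\|^{2}.$$

For the upper bound, we modify the function in Proposition \ref{prop:upper} before symmetrization. We attach the constant spinors $e_{+}((1,0))$ and $e_{+}((-1,0))$ to the two groups of particles, and then apply $(1+p\cdot\mathbf{s})/2$ to each particle. This is a differential operator, so it does not enlarge the support. It changes the rescaled function by $O(h)$, uniformly. Since $(p\cdot\mathbf{s}-1)(1+p\cdot\mathbf{s})/2=(|p|^{2}-1)/2$, the kinetic energy has the same limit as before.

For the lower bound, we let all the cutoffs and measurements act on $f_{+}$. Only $O(h^{4}\lra{H})$ particles lie in the upper band, and the kernel of $\Pi e_{+}^{*}$ decays rapidly. The potential enters only in Section \ref{sec:top}, where we now measure positions without regard to spin. We substitute $f_{+}=\sqrt2f_{\uparrow}-f_{-}$ in both variables, where $f_{\uparrow}$ is the first spin component. The component $\psi_{\uparrow\uparrow}$ is a symmetric scalar function, and the argument of Section \ref{sec:top} applies to it. Indeed, $v\geq c$ near the origin, and $\|s(p)f_{\uparrow}\|^{2}$ is controlled by the kinetic energy. Each term containing $f_{-}$ is bounded by $A_{\al}\otimes\Om_{\al}^{2}$, up to exchanging the particles, where $\sum_{\al}\lra{f,A_{\al}f}\lesssim\|f_{-}\|^{2}$. It is handled like the kinetic term there. The rest of the proof is unchanged.
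\end{proof}

\appendix
\section{Fourier facts and Poincar\'e-type lemmas}

\begin{lemma}\label{lem:weights}
$1.$ Let $k\geq0$ be an integer. A Fourier multiplier with bounded derivatives is bounded on $L^{2}(\lra{z/R}^{-2k}dz)$, uniformly in $R\geq1$. The same holds for the operator that cuts $\widehat f$ off smoothly to a compact set and pushes it forward by a diffeomorphism.\\
$2.$ There is a rapidly decreasing probability density $\Upsilon$ on $\R$ such that
\begin{equation}\label{eq:gabor}
\int|\sG f(t,y,\xi)|^{2}d\xi=\int\Upsilon(y-y')|f(t,y')|^{2}dy'.
\end{equation}
For functions $a(x)$ and $b(\xi)$ with values in $\ell^{2}$,
$$\|\sG a-a\sG\|\lesssim\sup|\pa_{y}a|,\qquad\|\sG b(-i\pa_{y})-b(\xi)\sG\|\lesssim\sup|b'|.$$
$3.$ In the notation of Section \ref{sec:trans}, $\Pi_{j}\Om_{Q}\Pi_{j}\lesssim\sH_{Q}$.
\end{lemma}
\begin{proof}
The dual norm in part 1 is equivalent to $\sum_{|a|\leq k}R^{-|a|}\|\pa^{a}\widehat f\|_{L^{2}}$. So part 1 follows from Leibniz's rule and the chain rule. For \eqref{eq:gabor} and the first commutator, we write $\sG f=\int\check\chi(y-y')e^{i\xi(y-y')}f(t,y')\,dy'$ and use Plancherel's theorem in $\xi$. The second commutator bound follows from the compact support of $\chi$.

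The weights $\Om_{Q}^{\pm1}$ vary at most polynomially on the unit scale in $y$. By \eqref{eq:gabor} and duality, $\sG^{*}$ is bounded for the weight $\Om_{Q}$. We have $\Pi_{j}f=m\,\sG^{*}1_{S_{3}}\sG\Pi f$, where $m$ has bounded derivatives in the normalized variables. Part 3 now follows from part 1.
\end{proof}

We use the following form of Whitney's theorem \cite{Whitney}. An even function $f$ can be written as $f(s)=g(s^{2})$, with $\|g\|_{C^{k}[0,\infty)}\lesssim\|f\|_{C^{2k}}$, and the same holds with parameters. It follows by iterating the identity $g'(s^{2})=\frac12\int_{0}^{1}f''(as)\,da$.

\begin{lemma}\label{lem:division}
Let $b(p_{1},p_{2})$ be smooth, symmetric, and supported in $(\supp\Pi_{S})^{2}$. There is a function $m$, supported in $|\xi-2\xi_{S}|\leq40K$, such that $b(p_{1},p_{2})=m(p_{1}+p_{2})$ whenever $p_{1}$ and $p_{2}$ lie on the unit circle. In the normalized variables, $m$ has uniformly bounded support and $\|m\|_{C^{17}}\lesssim\|b\|_{C^{34}}$.
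\end{lemma}
\begin{proof}
In the normalized variables, the arc in $\mathcal{O}$ is the graph of a function $\varphi$ with $\varphi''\leq-1$. The two points over $\zeta\pm k$ have the sum
$$P=(2\varphi(\zeta)-s^{2},2\zeta),\qquad s=k\Big(-\int_{-1}^{1}(1-|a|)\varphi''(\zeta+ak)\,da\Big)^{1/2}.$$
The function $s$ is smooth and odd in $k$. Since $|\pa_{k}(s^{2})|\geq2|k|$, we have $\pa_{k}s\gtrsim1$ on the relevant range. Thus, on pairs of points of the arc, $b$ is a compactly supported smooth function of $(\zeta,s)$. By symmetry, it is even in $s$. Whitney's theorem makes it a $C^{17}$ function of $(\zeta,s^{2})$, and these are smooth coordinates for $P$. We extend it to negative values of $s^{2}$ by higher-order reflection and a cutoff. This defines $m$.

In the original variables, $s^{2}<0$ means $|P|>2$, and such a $P$ is not a sum of two points of the circle. Every other $P\in\supp m$ is a nonzero sum of two points of the arc. It has no other representation as a sum of two points of the circle. So the identity holds on the whole circle.
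\end{proof}

\begin{lemma}\label{lem:poincare}
We use the normalized variables of $S_{1}$ and the notation of Section \ref{sec:trans}. Let $\widehat\psi$ be supported in $\supp\Pi_{1}\times\supp\Pi_{2}$, and let $R\geq2$. Then
$$\int_{\R^{4}}\lra{z/R}^{-36}|\psi|^{2}\lesssim R^{2}\int_{\R^{2}}\lra{X/R}^{-16}|\psi(X,X)|^{2}dX+R^{2}\log R\sum_{j=1}^{2}\int_{\R^{4}}\lra{z/R}^{-16}|K^{-2}\sigma_{j}\psi|^{2}.$$
\end{lemma}
\begin{proof}
The map $(p_{1},p_{2})\mapsto(p_{1}+p_{2},K^{-2}\sigma_{1},K^{-2}\sigma_{2})$ is injective on $\{\xi_{1}<\xi_{2}\}$ by strict concavity. Its Jacobian is the difference of the slopes of the curve, which is bounded below near $\supp\widehat\psi$. So it is a diffeomorphism there, with uniform bounds. Define
$$u(X,s)=\int e^{i(p_{1}+p_{2})\cdot X+iK^{-2}(\sigma_{1}s_{1}+\sigma_{2}s_{2})}\widehat\psi(p_{1},p_{2})\,dp_{1}dp_{2}.$$
Up to normalization, $u(X,0)=\psi(X,X)$, and $-i\pa_{s_{j}}$ corresponds to $K^{-2}\sigma_{j}$. By Lemma \ref{lem:weights}, it suffices to prove the corresponding inequality for $u$.

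Fix $X$, and let $\bar u(a)$ be the mean of $u$ over the circle $|s|=a$. Since $u$ has bounded Fourier support,
$$\sup_{|s|\leq1}|u(s)-u(0)|^{2}\lesssim\int\lra{s}^{-16}|\nabla_{s}u|^{2}.$$
By the Cauchy-Schwarz inequality, $|\bar u(a)-\bar u(1)|^{2}\lesssim\log a\int_{|s|<a}|\nabla_{s}u|^{2}$. Poincar\'e's inequality on the disc then gives, for $a\geq2$,
$$\int_{|s|<a}|u|^{2}\lesssim a^{2}|u(0)|^{2}+a^{2}\log a\int\lra{s/a}^{-16}|\nabla_{s}u|^{2}.$$
We take $a=2^{k}R$, multiply by $2^{-20k}\lra{X/R}^{-16}$, sum over $k\geq0$, and integrate in $X$.
\end{proof}

\begin{lemma}\label{lem:strichartz}
Let $1\leq A\leq K''^{2}$ and $K''\leq K'\leq c_{0}/h$. Let $B$ be a $K'$-box of $S'$, and put $g=\sigma\beta(\sigma/A)\Pi_{S'}f$. Then
$$\|g\|_{L^{2}(B)}^{2}+\|g\|_{L^{6}(B)}^{2}\leq C_{A}\sum_{\al''}\Om_{B}(\al'')\lra{f,E_{\al''}f},$$
where $\al''$ runs over the cells of the dyadic intervals of length $K''$ within distance $21K'$ of $\xi_{S'}$.
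\end{lemma}
\begin{proof}
On the relevant frequencies, $|\tau_{h}''|\geq1$. By van der Corput's lemma, the kernel of $e^{it\tau_{h}(-i\pa_{y})}$, cut off to these frequencies, is $O(|t|^{-1/2})$. This decay implies the Strichartz estimate $\|e^{it\tau_{h}(-i\pa_{y})}u\|_{L^{6}(\R^{2})}\lesssim\|u\|_{L^{2}(\R)}$; see \cite{KT}. Integrating in $\sigma$, we get $\|u\|_{L^{6}}\leq C_{A}\|u\|_{L^{2}}$ for functions on $\R^{2}$ with Fourier support in $|\sigma|\lesssim A$.

Take a Schwartz function $\zeta$ of the box coordinates with $|\zeta|\geq1$ on $B$ and with Fourier support in the unit ball. Multiplication by $\zeta$ changes $\xi$ by $O(1/K')$ and $\sigma$ by $O(1)$. Let $(\theta_{S''})$ be a smooth partition of unity in $\xi$ subordinate to the doubles of the intervals $S''$ of length $K''$. The left side in the lemma is at most
$$C_{A}\|\zeta g\|_{L^{2}}^{2}\lesssim C_{A}\sum_{S''}\|\zeta\,\theta_{S''}g\|_{L^{2}}^{2}.$$
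We have $\theta_{S''}g=m\Pi_{S''}f$ with $m=\theta_{S''}\sigma\beta(\sigma/A)\Pi_{S'}$. In the variables dual to the box coordinates, the derivatives of $m$ are bounded by $C_{A}$. By Lemma \ref{lem:weights}, each term is at most $C_{A}\int\Om_{B}|\Pi_{S''}f|^{2}$. The cells of $S''$ have bounded diameter in the box coordinates, and the lemma follows.
\end{proof}

\end{document}
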